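\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\LL{\mathcal L}
\newcommand\G{\mathcal G}
\newcommand\HH{\mathbb H}
\newcommand\Rb{\overline R}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[On isolated representations and Arthur packets]
{On isolated representations and Arthur packets: the exact bound for the corank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
M. Tadi\'c conjectured that each isolated point of the unitary dual of a symplectic or split odd orthogonal $p$-adic group is of critical type and belongs to an Arthur packet. This was known in corank at most $4$. We prove it in corank at most $21$, and show that $21$ is the best possible bound.
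\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field of characteristic $0$, and let $S_n$ be $\Sp(2n,F)$ or the split group $\SO(2n+1,F)$. An irreducible representation $\pi$ of $S_n$ is a subquotient of some
$$
\nu^{z_1}\rho_1\times\dots\times\nu^{z_k}\rho_k\rtimes\sigma,\qquad z_i\geq0,
$$
where the $\rho_i$ and $\sigma$ are irreducible, unitarizable and cuspidal. The number $k$ is the corank of $\pi$. For a selfcontragredient $\rho$, let $\alpha_{\rho,\sigma}\in\frac12\Z_{\geq0}$ be the number for which $\nu^{\alpha_{\rho,\sigma}}\rho\rtimes\sigma$ reduces. One says that $\pi$ is of critical type if all $\rho_i$ are selfcontragredient and each non-empty set $\{z_i;\rho_i\cong\rho\}$ is a $\Z$-segment containing $\alpha_{\rho,\sigma}$. The subject of this paper is Conjecture 1.1 of \cite{T22}.

\begin{conjecture}[Tadi\'c]\label{conj}\
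\begin{enumerate}
\item For representations of critical type, unitarizability is equivalent to membership in an Arthur packet.
\item Isolated points of the unitary dual of $S_n$ are of critical type.
\item Isolated points of the unitary dual of $S_n$ belong to Arthur packets.
\end{enumerate}
\end{conjecture}

Theorem 1.2 of \cite{T22} confirms the conjecture for generic representations, for unramified representations, and in corank $\leq3$. H. Atobe and A. M\'inguez later proved claim (1) in general \cite{AM}, so that (2) implies (3). B. Liu, C.-H. Lo and B. Wen obtained (2) and (3) in corank $4$ \cite{LLW}. In coranks $3$ and $4$ these two claims were read off from complete lists of unitarizable representations. We do not use such lists, and we find exactly how far the bound on the corank can be moved.

\begin{theorem}\label{main}\
\begin{enumerate}
\item Conjecture \ref{conj} holds for all representations of corank at most $21$.
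\item The bound is sharp. For each $F$ and for both series of groups, there is an isolated representation of corank $22$ which is not of critical type and is not in any Arthur packet.
\end{enumerate}
\end{theorem}

In particular, the conjecture holds for the whole unitary dual of $S_n$ if $n\leq21$. The representation in (2) exists whenever $\alpha_{\rho,\sigma}\in\frac{15}2+\Z_{\geq0}$, for example on $\SO(101,F)$. We do not determine the smallest rank in which the conjecture fails.

Here is the idea of the proof. We expand representations as Laurent polynomials in the Speh representations $u_\rho(a,b)$, which we place at the points $(a,b)$ of a quadrant. The terms of a unitarizable representation are related by local moves. They are described by height functions on the quadrant, branched at the Jordan blocks of an A-parameter. If $\pi$ is not of critical type, some of the moves are confined to a bounded region. When the heights in this region are single-valued, $\pi$ lies inside a complementary series. When the region can be cut open from its branch point to a side of the quadrant, $\pi$ lies at the end of a complementary series. A count shows that one needs corank $22$ to prevent all such cuts.

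Several ideas come from earlier work. Inducing with Speh representations in order to exploit unitarizability is the starting point of \cite{AM}. In \cite{Lo} it is repeated until one arrives at a product of Speh representations. Our expansions are of the same nature as those of matrix entries in principal and almost principal minors \cite{KP}, \cite{STW}. The heights were suggested by the non-vanishing criterion of B. Xu and H. Atobe for the construction of C. M\oe glin. The use of a non-scalar intertwining operator against unitarizability follows \cite{MT}, and Lemma \ref{lift} adapts a triangularity argument known for cluster algebras \cite{Qin}.

Section \ref{s:not} collects notation and quoted results. The expansions are introduced in section \ref{s:exp}, and their combinatorics is developed in section \ref{s:diag}. Sections \ref{s:irr} and \ref{s:unit} relate them to irreducibility and unitarizability. In section \ref{s:def} we construct complementary series. The two claims of Theorem \ref{main} are proved in sections \ref{s:21} and \ref{s:22}.

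\section{Notation}\label{s:not}

We use $\nu$, $\times$, $\rtimes$, $\delta(\Delta)$ and $u_\rho(a,b)$ as in \cite{T22}. Fix $\sigma$ and a selfcontragredient $\rho$. Put $\alpha=\alpha_{\rho,\sigma}$ and $u(a,b)=u_\rho(a,b)$, with $u(a,b)=1$ if $ab=0$. A \emph{line} $\LL$ is one of the sets $\Z$ and $\frac12+\Z$. It is \emph{good} if $\alpha\in\LL$, and \emph{bad} otherwise. The \emph{letters} of a representation are the numbers $|z|$, with multiplicities, for which $\nu^z\rho$ is in its cuspidal support.

\subsection{Jantzen decomposition}\label{ss:J}
Partition the cuspidal representations of general linear groups into the sets $\nu^\Z\rho'\cup\nu^\Z\tilde\rho'$. By \cite{J}, an irreducible $\pi$ with partial cuspidal support $\sigma$ is the same as a collection of irreducible components, one for each of these sets. If $\tau$ is supported in one set, the composition series of $\tau\rtimes\pi$ is computed in that component alone. If $\nu^\Z\rho'\neq\nu^\Z\tilde\rho'$, the possible components are the representations $\tau\rtimes\sigma$ with $\tau$ irreducible and supported in $\nu^\Z\rho'$.

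\subsection{Unitarizability}\label{ss:U}
We call $\pi$ weakly real if all $\rho_i$ are selfcontragredient, and half-integral if moreover all $z_i\in\frac12\Z$. A weakly real irreducible representation is Hermitian. Each irreducible unitarizable representation is $\theta\rtimes\pi'$, where $\theta$ and $\pi'$ are unitarizable, $\pi'$ is weakly real, and no twist by a real power of $\nu$ of a selfcontragredient representation is in the support of $\theta$ \cite[Theorem 4.2]{T09}.

We use the following standard facts without comment (see \cite{T88}, \cite{MT}). In a connected family of irreducible Hermitian induced representations, all members are unitarizable if one is. If the inducing parameters of irreducible unitarizable induced representations converge, then all irreducible subquotients of the limit are unitarizable, and they are exactly the limit points in the unitary dual. If an irreducible representation induced from a Hermitian one is unitarizable, so is the inducing representation.

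We say that a weakly real irreducible $\pi$ is \emph{induced} if $\pi\cong\tau\rtimes\pi'$ with $\tau\neq1$. Such a $\pi$ is never isolated, as one sees from $\nu^s\tau\rtimes\pi'$ for small real $s$. Using also $\nu^{is}\theta\rtimes\pi'$ and \ref{ss:J}, we see that isolated representations are half-integral.

\subsection{Speh representations}\label{ss:speh}
A product of representations $\nu^{s_i}u(a_i,b_i)$ is irreducible if
$$
|s_i-s_j|<1+\tfrac12(|a_i-a_j|+|b_i-b_j|)
$$
for all $i,j$ \cite{T14}. The representation $\nu^su(a,b)\times\nu^{-s}u(a,b)$ is unitarizable for $|s|<\frac12$, and $u(a,b)$ is a prime element of the Grothendieck ring \cite{T86}. In this ring $u(a,b)$ is the determinant of the matrix $(\delta([\nu^{y_i}\rho,\nu^{z_j}\rho]))$, where $[\nu^{y_i}\rho,\nu^{z_i}\rho]$ are its $b$ Langlands segments. Further,
\begin{equation}\label{T}
\nu^{\frac12}u(a,b)\times\nu^{-\frac12}u(a,b)=u(a,b+1)\times u(a,b-1)+u(a+1,b)\times u(a-1,b).
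\end{equation}
For both formulas, due to Tadi\'c, see \cite{LM14}.

\subsection{Poles of intertwining operators}
For irreducible representations $x,y$ of general linear groups, let $o(x,y)$ be the order of the pole at $s=0$ of the standard operator $\nu^sx\times y\to y\times\nu^sx$. Its composition with the standard operator in the opposite direction is a scalar function, multiplicative in the cuspidal supports. Let $e(x,y)$ be the order of the pole of this function. Then $2o-e$ is the invariant $\Lambda$ of \cite{KKKO} (see \cite{LM18} for the $p$-adic setting). For a Speh representation $x$, the following holds \cite[sections 3.2, 4.1 and 10]{KKKO}.

\begin{itemize}
\item[(P1)] $o(x,y)+o(y,x)\geq e(x,y)$, with equality if and only if $x\times y$ is irreducible. For $y=\nu x$ the difference is $1$.
\item[(P2)] $o(x,z)\leq o(x,y)+o(x,y')$ for each irreducible $z\leq y\times y'$. If $x\times y$ is irreducible, equality holds for some $z$.
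\item[(P3)] If $y=x$, equality holds for exactly one $z$. This $z$ has multiplicity one, and it determines $y'$.
\end{itemize}
Properties (P2) and (P3) hold also with the arguments of $o$ interchanged. Note that by (P1), equality holds in (P2) for all $z$ if both $x\times y$ and $x\times y'$ are irreducible.

\subsection{A-packets}\label{ss:A}
An A-packet $\Pi_\psi$ is a set of irreducible unitarizable representations (\cite[Theorem 2.2.1]{Ar}, \cite{M11}). A sum of its members with signs is stable, and transfers to the twisted character of the product of the Speh representations given by $\psi$. The transfer is injective and commutes with parabolic induction. Jordan blocks which are not of good parity contribute an irreducible induction from Speh representations \cite[Theorem 6]{M06}.

In good parity we shall need, once, the results of \cite{Xu}, \cite{At1}, \cite{At2}, in the form given in \cite{BS}. Write a block $(\rho,a,b)$ as the interval $[B,A]=[\frac{a-b}2,\frac{a+b}2-1]$. An order on the blocks is admissible if $i$ precedes $j$ whenever $A_i<A_j$ and $B_i<B_j$. The members of $\Pi_\psi$ are labelled by integers $\mu_i\equiv b_i \pmod 2$. Two successive nested intervals can be interchanged. Then the smaller one keeps its label $\mu$, and the label $\mu'$ of the bigger one becomes $2\mu-\mu'$. Apart from a sign condition, a labelling occurs if and only if
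\begin{equation}\label{NV}
|\mu_i|\leq b_i,\qquad |\mu_i-\mu_{i-1}|\leq|A_i-A_{i-1}|+|B_i-B_{i-1}|
\end{equation}
in every admissible order and, in an order with increasing $B_i$, each $\mu_i$ lies in an interval depending only on its block. For $\pi\in\Pi_\psi$ and $(\rho,a,b)$ of good parity, $u(a,b)\rtimes\pi$ is the sum of the distinct representations obtained by inserting two successive copies of this block with a common label, in all ways allowed by these inequalities.

\subsection{Change of the reducibility point}
Fix a line $\LL$. Let $R$ be the Grothendieck ring of the representations of general linear groups supported in $\nu^\LL\rho$. It is a polynomial ring in the $\delta(\Delta)$, and together with its irreducible elements it does not depend on $\rho$. Let $\tau\mapsto\bar\tau$ be the map onto the quotient $\Rb$ of $R$ by the relations $\delta(\Delta)=\delta(\Delta)\tilde{\ }$.

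Choose a cuspidal $\sigma_\beta$ having a very large reducibility point $\beta\in\LL$ (for some choice of $\rho$). As long as the letters are smaller than $\beta$, the Langlands classification shows that $\bar\tau\mapsto\tau\rtimes\sigma_\beta$ identifies $\Rb$ with the Grothendieck group of the representations supported in $\nu^\LL\rho$ and $\sigma_\beta$. In this sense we speak of irreducible elements of $\Rb$.

Let $L\in\LL$ be large, and let $L\ll K\ll\beta$. Put $Y=1$ if $\LL$ is bad or $\alpha>L$. Otherwise put
$$
Y=\nu^{\alpha+K}u(K,K)\rtimes\sigma_\beta .
$$
By \cite[Theorem 1.2]{LT} and \ref{ss:speh}, $\nu^su(K,K)\rtimes\sigma_\beta$ is irreducible for $0\leq s\leq\alpha+K$. So $Y$ is irreducible and unitarizable. An irreducible element of $\Rb$ is \emph{relevant} if it is a constituent of $\bar\tau Y$ for a representation $\tau$ with letters $\leq L$.

\begin{proposition}\label{transfer}
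There is an additive map $\Phi$ from the span of the relevant elements to the Grothendieck group of the representations supported in $\nu^\LL\rho$ and $\sigma$, such that $\Phi(Y)=\sigma$ and $\Phi(\bar\tau c)=\tau\rtimes\Phi(c)$ when $\tau$ has letters $\leq L$. It sends irreducible elements to zero or to distinct irreducible representations. If $Y=1$, none is sent to zero.
\end{proposition}

\begin{proof}
By \cite{H} and \cite{Lu} (see also \cite{So}) we may work, compatibly with induction, with modules over graded Hecke algebras of type $B$. Put $c_\alpha(z)=1-\alpha/z$, and let $r_i$ be the simple reflections of $W(B_n)$. The algebra $\HH_n(\alpha)\subset\C(z_1,\dots,z_n)\rtimes W(B_n)$ is generated by the polynomials and by
$$
T_i=1+c_1(z_i-z_{i+1})(r_i-1)\quad(i<n),\qquad T_n=1+c_\alpha(z_n)(r_n-1).
$$
Now $Y$ is a module over some $\HH_m(\beta)$. For a subquotient $M$ of $\tau\rtimes Y$ put $\Phi(M)=\operatorname{Hom}_{\HH_m(\beta)}(Y,M)$. Every weight of $Y\neq1$ starts with $\pm(\alpha+K)$. So by the geometric lemma, the part of $\tau\rtimes Y$ where $\HH_m(\beta)$ has the central character of $Y$ has $2^n\dim\tau$ factors, all isomorphic to $Y$. This part is semisimple over $\HH_m(\beta)$. Indeed, this is so when $\tau$ is a generic principal series, hence when it is a principal series over a ring of power series, and hence for subquotients. Thus $\Phi$ is exact.

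The elements $z_i$ and $T_i$, $i<n$, act on $\Phi(M)$. We define the action of $T_n$. Let $z=z_n$, let $r\in W(B_{n+m})$ change the sign of $z$, and let $y$ run over the letters of $Y$. Put
$$
t=c_Y(z)\,r,\qquad c_Y(z)=c_\beta(z)\prod_yc_1(z-y)c_1(z+y).
$$
Then $t$ is the element of $\HH_{n+m}(\beta)$ attached to $r$, plus shorter terms. Near a point $z=z_0\neq0$ of $[-L,L]$, the operator $t$ is regular on $\Phi(M)$, since it acts as that element followed by the projection to the generalised eigenspace of $-z_0$ and of the central character of $Y$. Near $z=0$, the operator $t-c_Y(z)$ is regular. Indeed, $t=\varphi'(T_{n+m}-1+c_\beta)\varphi$, where $\varphi,\varphi'$ move $z$ past the $y$'s. These are regular because $y\ne0$, and $\varphi'\varphi=\prod_yc_1(z-y)c_1(y-z)$ agrees with $c_Y/c_\beta$ at $0$.

For $Y\ne1$ the product telescopes:
$$
c_Y(z)c_Y(-z)=c_\beta(z)c_\beta(-z)\,\frac{(z^2-\alpha^2)(z^2-(\alpha+2K)^2)}{(z^2-(\alpha+K)^2)^2}.
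$$
So in all cases there is a function $g$, invertible near each point of $\LL\cap[-L,L]$, such that $(gc_Y)(z)(gc_Y)(-z)=c_\alpha(z)c_\alpha(-z)$, and $gc_Y=c_\alpha$ near $0$ if $0\in\LL$. Then $(gc_Y/c_\alpha)r$ satisfies the relations of $r_n$, and $T_n=gt+1-c_\alpha$ is regular. Therefore $\Phi(M)$ is an $\HH_n(\alpha)$-module.

Since $g$ is invertible, the natural map $\tau\rtimes\Phi(Y)\to\Phi(\tau\rtimes Y)$ is bijective on the graded pieces given by the geometric lemma. That lemma gives also $\Phi(\bar\tau c)=\tau\rtimes\Phi(c)$, by comparison of weights. A submodule $N\subset\Phi(M)$ generates in $M$ a quotient of $N\rtimes Y$, whose image under $\Phi$ is therefore $N$. Applying this to an irreducible $M$, and to the graph of an isomorphism $\Phi(M)\cong\Phi(M')$, we get the remaining claims.
\end{proof}

In particular, irreducibility in $\Rb$ does not depend on $\sigma_\beta$.

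\section{Expansions in Speh representations}\label{s:exp}

\subsection{The quadrant}
A \emph{point} is an element $p=(a,b)$ of $\Z_{>0}^2$. It is a \emph{vertex} if $\frac{a+b}2\in\LL$, and a \emph{face} otherwise. The two notions are interchanged when we change the line. Pairs with $ab=0$ are \emph{axis points}. Given $p$, we write $N,S,E,W$ for $(a,b+1)$, $(a,b-1)$, $(a+1,b)$, $(a-1,b)$. For a face these are its \emph{corners}. A vertex has four \emph{neighbours} $NE,NW,SE,SW$, to which it is joined by \emph{edges}. Corners and neighbours may be axis points.

A vertex $(a,b)$ lies in the \emph{row} $\frac{a+b}2$ and in the \emph{column} $\frac{a-b}2$. To the \emph{right} means in a bigger column. The \emph{levels} of the vertex are
$$
\tfrac{|a-b|}2,\ \tfrac{|a-b|}2+1,\ \dots,\ \tfrac{a+b}2-1.
$$
The support of $u(a,b)$ is the sum of the segments $[\nu^{-l}\rho,\nu^l\rho]$ over these $\min(a,b)$ levels $l$. The faces between the rows $l$ and $l+1$ form the \emph{strip} $l$.

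For a vertex $v$ and a face $w$ put $x_v=u(v)$ and $x_w^\pm=\nu^{\pm1/2}u(w)$. Let $x_w\in\Rb$ be the common image of $x_w^\pm$. Variables at axis points are $1$. By \eqref{T},
\begin{equation}\label{rel}
x_w^+x_w^-=x_Nx_S+x_Ex_W,\qquad x_v\cdot\nu x_v=x_N^+x_S^++x_E^+x_W^+ .
\end{equation}
These relations are symmetric under the transposition $(a,b)\mapsto(b,a)$. So each combinatorial statement below has a transposed version.

A \emph{monomial} is a product $\prod x_v^{n_v}\prod x_w^{e_w}$ with $n_v\in\Z$ and $e_w\in\{0,1\}$. The faces with $e_w=1$ are its \emph{saddles}. A \emph{signed monomial} is a product $\prod x_v^{n_v}\prod(x_w^\pm)^{e_w}$ with $e_w\geq0$ and one sign for each face. Either is \emph{ordinary} if all $n_v\geq0$.

\begin{lemma}\label{basis}\
\begin{enumerate}
\item The signed monomials form a basis of $R[x_v^{-1}]$, and the monomials form a basis of $\Rb[x_v^{-1}]$ (all $x_v$ are inverted). An element with letters $\leq k$ involves only points with $a+b\leq2k+2$, and has no negative exponents in the row $k+1$.
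\item Ordinary monomials, signed or not, are irreducible. Hence the expansion of a representation has non-negative coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
In the determinant for $x^\pm_{(a,b)}$, the segment of length $a$ with centre $\pm\frac b2$ has the cofactor $x_{(a,b-1)}$, and all other entries have centres closer to $0$. Segments with centre $0$ are the $x_{(a,1)}$. Induction on the centre and \eqref{rel} give spanning, and the last claim of (1). When listed by increasing $b$, each of the $x_v$ and $x_w^+$ involves a new segment, so they are algebraically independent. For the same reason the $x_v$ are algebraically independent in $\Rb$. The $x_w$ are square roots of distinct irreducible polynomials in them. This proves (1).

Ordinary signed monomials are irreducible by \ref{ss:speh}. Products of the $x_v$ are irreducible in $\Rb$ by \ref{ss:A} and Proposition \ref{transfer}, applied to a $\sigma$ for which $\LL$ is bad. Let $m$ be an ordinary monomial with $k$ saddles $w$, and let $c$ be a constituent of $m$. Then $c\prod x_w$ is a non-empty subsum of the $2^k$ irreducible terms of $m\prod x_w$. By (1) it is divisible by $\prod x_w^2$ in $\Z[x_v^{\pm1}]$. Putting all $x_v=1$, we see that it is the whole sum. So $c=m$.
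\end{proof}

\subsection{Flips}
Suppose that $n_v=-1$ in a monomial $m$. We then say that $v$ is \emph{flippable}. The \emph{flip} of $m$ at $v$ replaces $e_w$ by $1-e_w$ for the faces $w$ with corner $v$, and replaces
\begin{equation}\label{flip}
n_z\quad\text{by}\quad n_z+e_w+e_{w'}-1
\end{equation}
for each vertex $z$ neighbouring $v$, where $w,w'$ are the faces having both $v$ and $z$ as corners. By \eqref{rel}, the flip $m'$ is characterised by the fact that $x_Nx_Sm$ and $x_Ex_Wm'$ have the same term of lowest degree in $x_v$. Flipping twice gives back $m$.

\begin{lemma}\label{polar}
Suppose that the lowest degree of $x_v$ in $c\in\Rb$ is $-d<0$. Then $x_Nx_Sc$ and $x_Ex_Wc$ have the same non-zero part of degree $-d$ in $x_v$.
\end{lemma}

\begin{proof}
The twists of \eqref{T} are exchange relations of the cluster algebra of the square lattice, with initial cluster $\{x_v,x_w^+\}$. By the Laurent phenomenon \cite{FZ}, all $\delta(\Delta)$, hence all elements of $R$, are Laurent polynomials in the cluster in which $x_v$ is replaced by $\nu x_v$.

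Let $\mathcal B$ be the ring spanned by the monomials with $n_v\geq0$, and put $P_\pm=x_Nx_S\pm x_Ex_W$. By \eqref{rel}, $P_+P_-=x_vQ$, where $Q$ is a polynomial in the vertex variables not divisible by $x_v$. The image of $\nu x_v$ is $Q/P_-$. Hence $cP_-^nQ'\in\mathcal B$ for some $n\geq1$ and some polynomial $Q'$ of the same kind. Neither $Q'$ nor any $x_w$ is a zero divisor in $\mathcal B/x_v\mathcal B$, and there $P_-^2=2x_Nx_SP_-$. So $x_v^dcP_-\in x_v\mathcal B$.
\end{proof}

\begin{definition}
An element of $\Rb[x_v^{-1}]$ is \emph{thin} if all exponents in it are $\geq-1$. A \emph{class} is a finite set of thin monomials which is an orbit under flips. We identify it with its sum. A vertex is \emph{mobile} in a class $c$ if it is flippable in some monomial of $c$. Other vertices, and axis points, are \emph{frozen}. We denote by $\Gamma(c)$ the set of the mobile vertices and of the faces which are saddles of some monomial of $c$.
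\end{definition}

By Lemma \ref{polar}, a thin element of $\Rb$ is a combination of classes. Every face with a mobile corner is in $\Gamma(c)$.

The monomials of a class $c$ have the same (a priori virtual) multiset of letters. Let $N_l=N_l(c)$ be the multiplicity of the letter $l$, doubled if $l=0$. The number of letters is
$$
\deg c=\tfrac12N_0+\sum_{l>0}N_l .
$$

\section{Diagrams}\label{s:diag}

This section is purely combinatorial.

\subsection{Paths}
A \emph{path} in a class is a sequence of successive flips. The saddles at its two ends determine the parity of the number of flips at each vertex (look at the face above a highest vertex with an odd number of flips). By \eqref{flip}, successive flips at vertices which are not neighbours can be interchanged. So after cancellations a path becomes \emph{reduced}: between any two flips at a vertex there is a flip at one of its neighbours. A \emph{chain} is a subsequence of a path in which successive vertices are neighbours.

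\begin{lemma}\label{paths}\
\begin{enumerate}
\item Let a path start with a flip at $z$, end with a flip at a neighbour $z'$, and have no other flips at $z$ or $z'$. After cancellations and interchanges these two flips become successive, and between them both faces with corners $z,z'$ are saddles.
\item The mobile neighbours of a frozen vertex are all flippable in one monomial.
\end{enumerate}
\end{lemma}

We shall use (1) mostly in the following form.
\begin{equation}\label{H}
\parbox{0.85\textwidth}{If flips at two neighbouring corners of a face $w$ have no flip at a corner of $w$ between them, then $w$ is a saddle between them.}
\end{equation}

\begin{proof}
First let $z,z'$ be flippable in one monomial. If neither common face is a saddle, a flip at $z$ gives $n_{z'}=-2$. If exactly one is a saddle, then $z$ and $z'$ can be flipped alternately for ever. By \eqref{flip}, four such flips restore all saddles and change the exponent at each of the other corners of the two faces by $\pm1$. One of these corners is a vertex, which contradicts finiteness. So both faces are saddles.

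We prove (1) by induction on the length of the path, which we may assume reduced. Take a longest chain from the first flip to the last, and suppose that it has more than one step. Let $y_1,y_2,y_3$ be successive terms of it which are three different corners of a face $w$. By maximality, $y_2$ is flipped only once between $y_1$ and $y_3$. If the fourth corner were not flipped between $y_1$ and $y_3$, then \eqref{H} for shorter paths would make $w$ a saddle both before and after the flip at $y_2$. This is absurd. So we can replace $y_2$ by the fourth corner. In other words, two successive perpendicular steps of a longest chain can be interchanged. Move all steps parallel to the edge $zz'$ to the beginning. The new chain has $z$ or $z'$ as an inner term, a contradiction.

Thus the longest chain has one step. Move the flips which can be reached from the first one by a chain to the right of the last one, and the others to the left of the first one. This proves (1).

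For (2), let $z$ be frozen, let some of its neighbours $y_i$ be simultaneously flippable, and let $y$ be another mobile neighbour. Take a shortest path which starts in a monomial where all $y_i$ are flippable and ends with a flip at $y$. Each of its flips is joined to the last one by a chain. Suppose that it flips some $y_i$ or a neighbour of $y_i$. By minimality a neighbour comes first. Adding a flip at $y_i$ at the beginning, we get a reduced path with a chain from $y_i$ to $y$. In a longest such chain, move the steps parallel to $y_iz$ to the beginning. The new chain passes through $z$, which is impossible. So all $y_i$ stay flippable.
\end{proof}

\subsection{Heights and pins}
The quadrant is tiled by \emph{cells}. These are the squares spanned by the corners of the faces, and the triangles with corners $(a,1),(a\pm1,0)$ or $(1,b),(0,b\pm1)$. A \emph{height} on a cell is a function on its corners which changes by $\pm1$ along each edge. On a triangle we require equal values at the two axis points. Up to a sign and a constant, a triangle has one height, and a face has three:
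\begin{itemize}
\item a \emph{saddle}, where $h(N)=h(S)$ and $h(E)=h(W)$;
\item \emph{vertical}, where only $h(N)=h(S)$; the face is then \emph{attached} to $N$ and $S$;
\item \emph{horizontal}, where only $h(E)=h(W)$; the face is then \emph{attached} to $E$ and $W$.
\end{itemize}
Thus the two edges of a cell at $v$ have opposite directions (one going up from $v$, the other down) exactly when the cell is attached to $v$. Given a type for each face, let $\val(v)$ be the number of faces attached to $v$. When we continue a height around $v$, its increments are multiplied by $(-1)^{\val(v)}$.

\begin{definition}
A \emph{diagram} consists of a type for each face, almost all vertical or almost all horizontal, and of integers $\psi(v)\geq0$ such that the numbers
$$
n_v=\tfrac12(\psi(v)+\val(v))-1
$$
are integers, almost all $0$. We say that there are $\psi(v)$ \emph{pins} at $v$. The monomial of the diagram has these exponents $n_v$ and the same saddles.
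\end{definition}

The monomial $1$ has the diagram with all faces vertical and one pin at each vertex $(a,1)$. Denote its pin function by $\psi_0$. The following observation is checked by passing along the row, starting from the vertex $(1,2l+1)$.
\begin{equation}\label{sweep}
\parbox{0.85\textwidth}{If the strip $l+1$ is vertical and $\psi$ is even at the vertices $(a,b)$, $b\geq2$, of the row $l+1$, then the strip $l$ is vertical and $\psi(2l+1,1)$ is odd.}
\end{equation}
In particular, only finitely many diagrams have a given $\psi$.

A vertex $v$ is flippable exactly when $\psi(v)=\val(v)=0$, and it is then a local extremum of the height. Reversing the four edges at $v$ gives a diagram with the same $\psi$, whose monomial is the flip. Therefore the monomial of any diagram belongs to a class.

Conversely, call a face \emph{free} in a class $c$ if it is not in $\Gamma(c)$.

\begin{lemma}\label{diagram}
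Each monomial of a class $c$ has a diagram in which all free faces are vertical. These \emph{vertical diagrams} correspond to each other under flips. In them:
\begin{enumerate}
\item A frozen vertex without pins has a frozen east neighbour ($NE$ or $SE$) and a frozen west neighbour ($NW$ or $SW$). The edges to its frozen east neighbours have the direction opposite to that of the edges to its frozen west neighbours.
\item Each frozen vertex $(a,1)$ carries a pin.
\item If a vertex $y$ is frozen and its $SE$ neighbour is mobile, then some vertex $y+(t,t)$, $t\geq0$, carries a pin.
\end{enumerate}
\end{lemma}

By transposition we get the \emph{horizontal diagrams}.

\begin{proof}
Let $w\in\Gamma(c)$ not be a saddle of $m$. Follow a path from $m$ until a corner of $w$ is flipped for the first time, and give $w$ the type not attached to that corner. By \eqref{H} this does not depend on the path. The types so defined follow the flips, so $\psi(v)=2n_v+2-\val(v)$ does not depend on $m$. It is $0$ if $v$ is mobile.

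Let $v$ be frozen. By Lemma \ref{paths}(2) we can reverse independently the edges from $v$ to its mobile neighbours. Each reversal changes, for both cells containing the edge, whether they are attached to $v$. If $v$ has no frozen neighbours, we reach $\val(v)\leq1$. Otherwise the edges to the frozen neighbours divide the cells at $v$ into groups, and we reach a monomial with at most one attached cell in each group. A group consisting only of the $E$ cell or the $W$ cell is not attached, because this cell is a triangle, a saddle, a free face, or a face whose only mobile corner is opposite to $v$. Hence $\val(v)\leq2$ in this monomial, and $\psi(v)\geq0$.

If $\psi(v)=0$, then $\val(v)$ is even and never $0$. So two edges to frozen neighbours have opposite directions. As we have just seen, two such edges on the same (east or west) side have the same direction. This gives (1), and (1) gives (2).

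For (3), suppose that no $y_t=y+(t,t)$ carries a pin. If $y_t$ is frozen and its $SE$ neighbour is mobile, then $y_{t+1}$ is frozen by (1). If the $SE$ neighbour of $y_{t+1}$ were frozen, then by (1) its height would differ from that of $y_t$, and the $SE$ neighbour of $y_t$ could not be flipped. So the $SE$ neighbours of all $y_t$ are mobile, which is absurd.
\end{proof}

A \emph{hole} of $c$ is a connected component of the set of frozen vertices (for the relation of being neighbours) which has no axis point as a neighbour. By (1), in a vertical diagram the westmost and the eastmost vertices of a hole carry pins. So each hole contains a pin, and a hole with only one pin is a single vertex.

\subsection{Counting letters}
Let $j_l$ be the number of pins having the level $l$. For any face, $N$ and $S$ together have the same levels as $E$ and $W$ together. Comparing a diagram with that of $1$, we get
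\begin{equation}\label{Nj}
N_l-N_{l+1}=j_l-1 .
\end{equation}
Changing a face $w$ of the strip $l$ from horizontal to vertical, with the monomial fixed, adds $E+W-N-S$ to $\psi$. This moves one level $l$ from the column on the left of $w$ to the column on its right, and moves no other level. Summing over columns, we get the following.
\begin{equation}\label{k}
\parbox{0.85\textwidth}{Let $\psi'-\psi=\sum_wk(w)(E+W-N-S)$, with $k$ constant on almost all faces. For $w$ in the strip $l$, the number of pins of level $l$ to the right of $w$ is bigger by $k(w)$ for $\psi'$ than for $\psi$.}
\end{equation}

We need one more formula for $N_r$, $r>0$. By transposition, assume that almost all faces are vertical. Take a very distant row $r'$. From each pin strictly between the rows $r$ and $r'$ draw a \emph{leg} in the direction $SW$, until it meets the row $r$ or an axis. Let $t(e)$ be the number of legs containing the edge $e$. Choose heights on the cells between the two rows so that the increments from the two sides of $e$ agree if $t(e)$ is even, and are opposite if $t(e)$ is odd. This is possible because $\psi\equiv\val\pmod2$. We normalise the sign so that the increments along the row $r'$, from left to right, add up to $2r'-2$.

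The \emph{contour} runs along the row $r$ from left to right, and along both sides of each edge with $t(e)$ odd (outwards on the left side and back on the right side). The two increments along such an edge are equal. Call them $\epsilon(e)$, and put $\epsilon(e)=0$ if $t(e)$ is even. Define the \emph{weight} of an edge of the row $r$ to be $1$ if its increment is $-1$, and $0$ otherwise. Define the weight of an edge of a leg to be the even number $t(e)-\epsilon(e)\geq0$.

\begin{lemma}\label{count}
The sum of all weights is $N_r$. If the row $r$ contains a mobile vertex, then $N_r\geq1$. If it meets a hole, then $N_r\geq2$ and $N_{r+1}\geq1$.
\end{lemma}

\begin{proof}
The increments around each cell add up to $0$, so those along the contour add up to $2r'-2$. The row $r$ has $2r$ edges. The length of a leg is the number of levels $\geq r$ of its pin, so $\sum t(e)=N_r+r'-1-r$ by \eqref{Nj}. This gives the formula.

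A flip at $v$ changes only the weights of the edges at $v$. Therefore, if we divide the edges into those lying in, and those lying between, the columns of some frozen vertices of the row $r$, each part has the same total weight throughout the class. A part containing a mobile vertex of the row has positive weight. A row which meets a hole has mobile vertices on both sides of it, and the next row has a mobile vertex or meets the hole.
\end{proof}

Suppose that a pin in a hole has the top level $A$. By \eqref{Nj}, $N_l\geq N_{A+1}\geq2$ for each of its levels $l$, and $N_{A+2}\geq1$. Since it has at least two levels,
\begin{equation}\label{six}
\text{a class with a hole has degree at least }6 .
\end{equation}
(All $N_l$ are non-negative, as Theorem \ref{classes} will show.)

\section{Classes and irreducible representations}\label{s:irr}

\subsection{Unitarizable representations are thin}
Let $\pi$ be irreducible and weakly real. For the moment assume $Y=1$. Then the component of $\pi$ on $\LL$ is $\Phi(c)$ for a unique irreducible $c\in\Rb$. For a vertex $v$, let $J(\pi)$ be the leading Laurent coefficient at $s=0$ of the standard operator $\nu^sx_v\rtimes\pi\to\nu^{-s}x_v\rtimes\pi$. Its square is a scalar. For real $s$, this operator defines the Hermitian form on $\nu^sx_v\rtimes\pi$.

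\begin{lemma}\label{scalar}
If $J(\pi)$ is a scalar, then $x_v$ has no negative exponent in $c$.
\end{lemma}

\begin{proof}
Put $x=x_v$, and let $y$ be a product of variables $x_{v'}$ and $x_w^+$. Then $x\times y$ is irreducible. The standard operator for $y\rtimes\pi$ is composed of the one for $\pi$ and of two operators for general linear groups. So its leading term is that for $\pi$ multiplied by a scalar $\gamma(y)$ and a power of $s$, and the same holds for each constituent of $y\rtimes\pi$. One of the two operators is taken at $-s$. Hence $\gamma(y)$ is $(-1)^{o(y,x)}$ times a number which depends only on the support of $y$.

By (P1) and (P3), the values of $o(\cdot,x)$ on the two constituents $x_N^+x_S^+$ and $x_E^+x_W^+$ of $x\times\nu x$ differ by $1$. So $\gamma(Mx_N^+x_S^+)=-\gamma(Mx_E^+x_W^+)$ for each product $M$ of vertex variables. Therefore $Mx_Nx_Sc$ and $Mx_Ex_Wc$ have no common constituent. If $x_v$ had a negative exponent, they would have a common monomial by Lemma \ref{polar}. For suitable $M$ all their monomials are ordinary, hence irreducible, and we get a contradiction.
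\end{proof}

\begin{proposition}\label{thin}
If $\pi$ is unitarizable, then $c$ is thin.
\end{proposition}

\begin{proof}
Let $x=x_v$. For small $s,t>0$ the representation $\nu^sx\times\nu^tx\rtimes\pi$ is irreducible. For $s=t$ it equals $\nu^sx\times\nu^{-s}x\rtimes\pi$, so it is always unitarizable. Let $t\to0$. For each summand $\pi'$ of $x\rtimes\pi$, we see that $\nu^sx\rtimes\pi'$ is unitarizable for small $s>0$. So $J(\pi')$ is semi-definite and has a scalar square, and hence is a scalar. By Lemma \ref{scalar}, $x_v$ has no negative exponent in $x_vc$.
\end{proof}

\subsection{Lifting to general linear groups}
Given a vertex $v$ and a face $w$ with corner $v$, let $y_w$ be the product of the variables at the two corners of $w$ neighbouring $v$. So $x_w^+x_w^-\equiv y_w$ modulo $x_v$. Let $m,m'$ be signed monomials with $n_v=-1$. We say that $m'$ is a \emph{lowering} of $m$ at $v$, and $m$ a \emph{raising} of $m'$, if $m'/m$ is a product of one factor for each face $w$ at $v$, of the form
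\begin{equation}\label{lower}
1/x_w^+\ \text{ or }\ x_w^-/y_w\quad(w=N,S),\qquad\qquad x_w^+\ \text{ or }\ y_w/x_w^-\quad(w=E,W).
\end{equation}

\begin{lemma}\label{lift}
Let $G$ be a finite set of signed monomials with all $n_v\geq-1$. Suppose that for each $v$ those with $n_v=-1$ are divided into pairs related by a lowering at $v$. Suppose that in each sequence of these moves which has no move at the $SE$ neighbour of $v$, lowerings and raisings at $v$ alternate. Then the sum of $G$ is a sum of irreducible elements of $R$.
\end{lemma}

\begin{proof}
Modulo the prime $x_v$, the ratio \eqref{lower} is $x_E^+x_W^+/x_N^+x_S^+=-1$. So the sum $\tau$ of $G$ has no pole along any $x_v$, and $\tau=\sum k_i\tau_i\in R$, with $\tau_i$ distinct and irreducible and $k_i\neq0$. We prove $k_i>0$ by induction on the number of vertices at which there are moves. If there are none, we use Lemma \ref{basis}. Otherwise we may assume that $G$ is connected under the moves. Let $v$ be such a vertex in the biggest column, and put $x=x_v$.

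Extend $o(x,\cdot)$ additively from the variables to the signed monomials. Apply (P1)--(P3) to the products in \eqref{rel}. We see that a move at $v'\neq v$ does not change this function, while all lowerings at $v$ change it by the same number $\pm1$. So it takes two values $t$ and $t+1$ on $G$. Write $\tau=\tau'+\tau''$ accordingly. By the inductive assumption, $x\tau'$ and $x\tau''$ are sums of irreducible elements. Multiply these by vertex variables until all signed monomials are ordinary, and use (P2). We find that their constituents $z$ satisfy
$$
o(x,z)\leq o(x,x)+t+1,\qquad o(z,x)\leq o(x,x)+e-t,
$$
where $e=e(x,\tau_i)$ does not depend on $i$. By (P3), the $\tau_i$ with the biggest $o(x,\tau_i)$ give distinct constituents of $x\tau$ with the coefficients $k_i$. Hence $o(x,\tau_i)\leq t+1$ for all $i$, and $k_i>0$ in the case of equality. In the same way $o(\tau_i,x)\leq e-t$, and $k_i>0$ in the case of equality. By (P1), one of the two equalities holds.
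\end{proof}

\begin{corollary}\label{even}
If each hole of a class $c$ contains an even number of pins, then $c=\bar\tau$ for a representation $\tau$.
\end{corollary}

\begin{proof}
Choose heights on the cells whose increments agree along each edge with a mobile end. This is possible, because a closed curve crossing only such edges surrounds only mobile vertices and whole holes. Carry this choice along the flips. The result depends only on the monomial, since so do the parities of the numbers of flips. Replace each saddle $x_w$ by $x_w^+$ if its corners $N,S$ are higher than $E,W$, and by $x_w^-$ otherwise. A flip from a maximum to a minimum becomes a lowering, and Lemma \ref{lift} applies.
\end{proof}

\subsection{Irreducibility of classes}

\begin{theorem}\label{classes}
The classes are exactly the thin irreducible elements of $\Rb$.
\end{theorem}

\begin{proof}
It is enough to show that each class is irreducible. We work over $\sigma_\beta$. Let $\psi\geq0$ agree with $\psi_0$ outside of rows much smaller than $\beta$. Its pins in the rows $\leq\beta$, together with the blocks of $\sigma_\beta$ which do not involve $\rho$, are the Jordan blocks of an A-parameter. Let $\Sigma(\psi)\in\Rb$ be the sum of those members of its packet which are supported in $\nu^\LL\rho$ and $\sigma_\beta$. Let $D(\psi)$ be the sum of the monomials of all diagrams with pins $\psi$. These monomials are distinct, as one sees by looking above a highest face where two diagrams differ. We show that $\Sigma(\psi)\equiv D(\psi)\pmod2$, and that each member of $\Sigma(\psi)$ is one class. By Lemma \ref{diagram} this proves the theorem.

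\subsubsection{The congruence}
For a vertex $v$ and a face $w$, both $X=\Sigma$ and $X=D$ satisfy
\begin{equation}\label{rec}
x_vX(\psi)\equiv X(\psi+2v),\qquad x_wX(\psi)\equiv X(\psi+N+S)+X(\psi+E+W)\pmod2 .
\end{equation}
For $\Sigma$ this follows from \eqref{T} by transfer. For $D$ the first formula is clear. In the second, multiplication by $x_w$ turns a vertical or horizontal $w$ into a saddle, and adds pins at the corners to which $w$ was attached. If $w$ is a saddle, \eqref{rel} gives a vertical face with new pins $N,S$ and a horizontal face with new pins $E,W$. The terms not obtained have a horizontal $w$ and pins $\psi+N+S$, or a vertical $w$ and pins $\psi+E+W$. They cancel in pairs.

Suppose that $\psi(a,b)$ is even for all $b\geq2$. If $\psi\equiv\psi_0\pmod 2$, both $\Sigma(\psi)$ and $D(\psi)$ are the same product of vertex variables. Otherwise $D(\psi)=0$ by \eqref{sweep}. Also $\Sigma(\psi)\equiv0$, since removing pairs of pins leads to a group smaller than that of $\sigma_\beta$.

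In general we use induction on the sum of $3^b$ over the vertices $(a,b)$ where $\psi$ is odd. Let such a vertex with $b\geq2$ be the corner $N$ of $w$, and put $\psi'=\psi-N+S$. Then $x_SX(\psi)\equiv x_wX(\psi')+X(\psi'+E+W)$, which completes the step.

\subsubsection{Members of packets}
A member $\pi$ is thin by Proposition \ref{thin}. We prove that it is one class by induction on the number of vertices which have a negative exponent in it. If there is at most one, its classes have no holes. They are then representations by Corollary \ref{even}, and we are done.

Otherwise take two such vertices $v,v'$. The summands of $x_v\pi$, $x_{v'}\pi$ and $x_vx_{v'}\pi$ are classes by the inductive assumption. By \ref{ss:A}, those of $x_vx_{v'}\pi$ are labelled by a set $\Omega$ of pairs $(\mu,\mu')$, and the others by the two projections of $\Omega$.

It is enough to impose \eqref{NV} for the orders in which the two copies of each inserted block are successive. Indeed, everything between the copies is nested with them, so we can bring them together on either side of a given successive pair $i,j$. This preserves $|\mu_i-\mu_j|$, unless the inserted interval contains one of $i,j$ and is contained in the other. In that case the inequality for $i,j$ follows from the two inequalities obtained by placing the copies between them. The bounds $|\mu_i|\leq b_i$ are treated in the same way. Passing both copies does not change the label of another block. Hence $\Omega$ is defined by upper and lower bounds for $\mu$, $\mu'$, $\mu+\mu'$ and $\mu-\mu'$.

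Such a set either is connected under changes of one coordinate, or lies on a line of slope $\pm1$. In the first case, all monomials of $\pi$ are connected by flips. In the second case, two monomials related by a flip at $v$ lie in one summand of $x_{v'}\pi$, hence in one summand of $x_v\pi$. They are then joined by a path without flips at $v$, which contradicts the parity of the number of flips.
\end{proof}

\subsection{Good lines}

\begin{proposition}\label{good}
Let $Y\ne1$, and consider only representations $\tau$ with letters $\leq L-2$.
\begin{enumerate}
\item $\Phi$ kills no constituent of $\bar\tau Y$.
\item If such a constituent is a product $fc'$ of irreducible elements, and $f$ has letters $\leq L-2$, then $c'$ is relevant.
\item Lemma \ref{scalar} and Proposition \ref{thin} remain true, for $L$ large enough.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $M$ be a high power of the product of the $x_v$ in the rows $\leq L$. The unitarizable representation $M\rtimes Y$ is a direct sum of classes $Y_i$ without mobile vertices in these rows. By Frobenius reciprocity, $\Phi(Y_i)\neq0$. Write $Y_i=m_iZ_i$, where $m_i$ is the product of the saddles in the strips $\leq L-2$. Then $M^2\bar\tau Y$ is a sum of classes $mZ_i$ with $m$ ordinary. Since $m_i\cdot mZ_i=mY_i$, we have $\Phi(mZ_i)\neq0$. If $\Phi$ killed a constituent $c$ of $\bar\tau Y$, it would kill $M^2c$, a contradiction.

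(2) Embed $c'$ into $\tau'\rtimes c''$, where $\tau'$ has letters $\leq L$ and $c''$ is irreducible of the smallest possible rank. By the geometric lemma, a Jacquet module of $fc'$ has a term $\theta\otimes c''$ where $\theta$ has letters $\leq L$. So $c''\leq\bar\tau''Y$ for some $\tau''$ whose letters are among those of $\tau$. Now (1) and minimality give $c''=Y$.

(3) Only the last sentence of the proof of Lemma \ref{scalar} needs a change. Since $Y$ is thin, exponents smaller than $-1$ can come only from $\tau$. So we can choose $M$ making both elements thin, and then a common monomial gives a common constituent by Theorem \ref{classes}.
\end{proof}

From now on $L$ is much larger than $\alpha$ and than all letters of the representations over $\sigma$ which we consider. We identify the component of a weakly real irreducible $\pi$ on a line with the corresponding relevant element of $\Rb$. \emph{If $\pi$ is unitarizable, its components on both lines are classes.}

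\section{Unitarizability}\label{s:unit}

Let $\pi$ be half-integral and irreducible, with components on the two lines being classes $c$ and $c^*$. Let $p$ be a point. By \ref{ss:J} and Theorem \ref{classes}, $\nu^tu(p)\rtimes\pi$ is irreducible in each of the following cases:
\begin{itemize}
\item $2t\notin\Z$;
\item $t=0$, and $p$ is frozen on the line where it is a vertex;
\item $t=\frac12$, and $p$ is free on the line where it is a face.
\end{itemize}
If $p$ is mobile, then $\nu u(p)\rtimes\pi$ involves $x_p^{-2}$ by \eqref{rel}. By Proposition \ref{thin},
\begin{equation}\label{bad}
\text{if $p$ is mobile, then $\nu u(p)\rtimes\pi$ has a non-unitarizable subquotient.}
\end{equation}

\begin{lemma}\label{disjoint}
If $\pi$ is unitarizable, then $\Gamma(c)\cap\Gamma(c^*)=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $p$ is mobile in $c$ and is a saddle of a monomial of $c^*$. Induce with the Speh representations at the corners of $p$, and pass to a summand. We may thus assume that these corners are frozen in $c^*$. Then $c^*/x_p$ is a class, so $\pi=\nu^{1/2}u(p)\rtimes\pi'$. The representations $\nu^tu(p)\rtimes\pi'$, $0<t<1$, are irreducible, hence unitarizable. This contradicts \eqref{bad}.
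\end{proof}

Consider $\Gamma(c)$ as a subgraph of the lattice $\Z^2$, and let $\Gamma_1$ be a connected component. Flips inside and outside $\Gamma_1$ involve different faces and non-neighbouring vertices, so they are independent. Hence
\begin{equation}\label{factor}
c=fc',\qquad\Gamma(f)=\Gamma_1,\qquad\Gamma(c')=\Gamma(c)\setminus\Gamma_1,
\end{equation}
for classes $f$ and $c'$. We normalise $f$ so that the lowest exponent of each of its frozen vertices is $0$. We call $f$ a \emph{factor} of $\pi$. We call it \emph{small} if $\frac{a+b}2\leq k_0+3$ on $\Gamma_1$, where $k_0$ is the maximum of $\alpha$ and of the letters of $\pi$. In this case $c'$ is relevant, by Proposition \ref{good}(2). So the letters of all small factors together are among the letters of $\pi$.

\begin{lemma}\label{replace}
Let $\pi'$ be half-integral and irreducible, with classes $c'$ on $\LL$ and $c^*$ on the other line. Let $U$ be a finite set of points which contains the faces at each of its vertices, and is disjoint from $\Gamma(c')$ and $\Gamma(c^*)$. Suppose that $c'$ does not involve $x_v$ for $v\in U$.
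\begin{enumerate}
\item Let each $p_i$ be a face in $U$ or a corner of such a face. Let $0\leq t_i<\frac12$, or let $0\leq t_i<\frac34$ if $p_i$ is a face occurring only once. Then $\prod\nu^{t_i}u(p_i)\rtimes\pi'$ is irreducible, and it is unitarizable if and only if $\pi'$ is.
\item Let $g$ be a class with $\Gamma(g)\subset U$ which involves only points $p_i$ as in (1). Then $gc'$ is a class. The representation $g\rtimes\pi'$, obtained by replacing $c'$ with $gc'$, is unitarizable if and only if $\pi'$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the components on the two lines are classes, and the others are irreducible by \ref{ss:J} and \ref{ss:speh}. So we can move all $t_i$ to $0$.

In (2), it is clear that $gc'$ is a class, and it lies in the span of the relevant elements. Put $\Pi=g\rtimes\pi'$. If $\Pi$ is unitarizable, induce with all $x_v$ mobile in $g$. The summands are of the form considered in (1), so $\pi'$ is unitarizable.

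Conversely, let $\pi'$ be unitarizable. We use induction on the number of mobile vertices of $g$, starting from (1). Choose a mobile $v$ with a frozen neighbour. Between two successive flips at any vertex, all its neighbours are flipped the same number of times modulo $2$. In a reduced path this number is odd, since otherwise a neighbour would give a closer pair of flips with the same property. So a reduced path flips $v$ at most once, and $x_vg$ is a sum of at most two classes.

By Lemma \ref{scalar}, $J(\Pi)$ is not a scalar. So the Hermitian representation $x_v\rtimes\Pi$ is an orthogonal sum of two inequivalent irreducible representations, on which $J(\Pi)$ has opposite eigenvalues. Both are unitarizable by the inductive assumption. If $\Pi$ were not unitarizable, the induced form would have opposite signs on them. Then $\nu^tx_v\rtimes\Pi$ would be unitarizable for small $t>0$. As $v\notin\Gamma(c^*)$, this would persist for $0<t<1$, contrary to \eqref{bad}.
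\end{proof}

\section{Complementary series}\label{s:def}

In this section and the next, $\pi$ is an isolated representation which is not of critical type. It is half-integral and not induced. Fix $\rho$ whose letters do not form a $\Z$-segment containing $\alpha$.

\subsection{Choice of a factor}\label{ss:choice}

\begin{lemma}
The representation $\pi$ has a small factor.
\end{lemma}

\begin{proof}
On the good line, $N_l(Y)=\max(l-\alpha,0)$ for $l\leq L$. If $l\geq\alpha$ is not a letter of $\pi$, then neither is $l+1$, because $j_l\geq0$ in \eqref{Nj}. So there is a line, with class $c$, and a letter $k$ of $\pi$ on it, such that $N_{k+1}(c)=0$ and $Y$ has no letters $\leq k$. The letters $\leq k$ are not linked to the letters $\geq k+2$. So $c=c_1c_2$, where $c_1\neq1$ is irreducible with letters $\leq k$, and $c_2$ is irreducible with letters $\geq k+2$.

For $l\geq1$, the sum
$$
\sum_{i=1}^{2l}\frac{x_{(i,2l+1-i)}\,x_{(i-1,2l-i)}}{x_{(i,2l-i)}\,x_{(i-1,2l+1-i)}}
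$$
is a class with the single letter $l$. So it is the image of $\nu^l\rho$. Now $c_2$ is a constituent of a product of such sums with $l\geq k+2$. Hence it involves only points with $a+b\geq2k+2$, and has no negative exponents in the row $k+1$. By Lemma \ref{basis}(1), this row is frozen in $c$. If a monomial of $c_1$ has a saddle, the component of $\Gamma(c)$ containing it gives a small factor. Otherwise $c_1$ is a product of vertex variables, and $\pi$ is induced.
\end{proof}

Since $\pi$ is not induced, Corollary \ref{even} shows that \emph{every small factor has a hole with an odd number of pins}. Among the small factors on both lines, choose $f$ for which the maximum of $a+b$ on $\Gamma(f)$ is the smallest. Let $\LL$ be its line. Write $c=fc'$ as in \eqref{factor}, and $\pi=f\rtimes\pi'$. By Lemmas \ref{disjoint} and \ref{replace}, $\pi'$ is unitarizable.

We shall apply Lemma \ref{replace} to sets $U\supset\Gamma(f)$ for which $\frac{a+b}2\leq k_0+1$. Its last assumption is then automatic. Namely, for $v\in U$ the exponent of $x_v$ in $c'$ is constant, and if it were positive, $\pi$ would be induced from $x_v$. Call $U$ \emph{available} if it satisfies the other assumptions.

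We can add to $\Gamma(f)$ the vertices of a hole together with their faces, or any vertex all of whose faces are in $\Gamma(f)$, and the set stays available. Indeed, a component of $\Gamma(c')$ or $\Gamma(c^*)$ meeting the added points could not leave them, and it would contradict the choice of $f$.

\subsection{Holes close to the axes}

\begin{proposition}\label{near}
All vertices $(a,b)$ of holes of $f$ satisfy $a,b\geq4$.
\end{proposition}

\begin{proof}
By transposition, suppose that a lowest vertex $P=(a,b)$ of a hole $H$ has $b=2$ or $3$. Use the horizontal diagrams. The neighbours $SW$ and $SE$ of $P$ are mobile. So $P$ carries a pin, and the face $w=(a,b-1)$ is a saddle of some monomial $m$ of $f$. Make $w$ vertical and remove a pin from $P$. If $b=3$, add a pin at $P'=(a,1)$. We get a diagram, whose monomial is $m/x_w$ if $b=2$, and $mx_{P'}/x_w$ if $b=3$. Let $g$ be its class.

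The frozen vertices of $f$ outside $H$ are frozen in $g$. Indeed, each of them still carries a pin, or lies between a higher and a lower frozen neighbour outside $H$ (Lemma \ref{diagram}). So none of them can be the first to be flipped. Add to $\Gamma(f)$ the hole $H$ with its faces, and $P'$ if $b=3$. This set is available, so $\pi_0=g\rtimes\pi'$ is unitarizable by Lemma \ref{replace}.

If $b=2$, then $\nu^tu(w)\rtimes\pi_0$ is irreducible for $0\leq t<\frac12$. If $b=3$, then $\nu^tu(P')\rtimes\pi_0$ is irreducible for $0\leq t<1$. At the end of this complementary series, $g$ is multiplied by $x_w$, respectively by $(x_w+x_{(a-1,1)}x_{(a+1,1)})/x_{P'}$. The product contains $m$. The constituents at the end are unitarizable, hence classes, so $\pi$ is one of them. Thus $\pi$ is not isolated.
\end{proof}

\subsection{Bands}
Assume that $f$ has only one hole, which is a vertex $P$ with one pin. For some $\ell\geq3$, let $q_0,\dots,q_\ell$ be successive elements of a row, where $q_\ell$ is on the axis $b=0$, and put $p_k=q_k+(1,1)$. The faces $w_k$ with corners $p_{k-1},p_k,q_k,q_{k-1}$, $1\leq k\leq\ell$, form a \emph{band}. A diagram gives a height $h$ on the band, up to a sign and a constant. We consider two kinds of diagrams, which fix the sign:
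\begin{itemize}
\item[(I)] $\psi(p_0)=1$, $\psi(q_0)=\psi(p_\ell)=0$, and $h(p_0)-h(q_\ell)=\ell-1$;
\item[(II)] $\psi(p_0)=0$, $\psi(q_0)=\psi(p_\ell)=1$, $h(q_0)-h(p_\ell)=\ell-1$, and $h(q_\ell)>h(p_\ell)$.
\end{itemize}
Both kinds are preserved by flips. Give the number $0$ to the edge $p_0q_0$, the number $k$ to $p_{k-1}p_k$ and to $q_{k-1}q_k$, and the number $\ell+1$ to $p_\ell q_\ell$. There are two routes around the band, from $p_0$ to $q_\ell$ in the case (I), and from $q_0$ to $p_\ell$ in the case (II). Each has exactly one ascending edge. Let $i$ be its number on the route along the $p_k$, and $j$ its number on the route along the $q_k$. Then $j\leq i$ in the case (I), and $i\leq j$ in the case (II). The face $w_k$ is a saddle if and only if exactly one of $i,j$ equals $k$.

If $i=j=k$, then $h(p_t)-h(q_t)$ is $1$ for all $t$ in the case (I), and $-1$ in the case (II). Reverse all edges $p_tq_t$ in the band, and change $\psi$ at $p_0,q_0,p_\ell$. This \emph{exchange} passes between the two kinds. It changes all $w_t$ from horizontal to vertical or conversely. Going from (I) to (II), it multiplies the monomial by $x_Ex_W/x_Nx_S$, taken at $w_k$.

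Suppose that $f$ has a diagram of kind (I) with $P=p_0$, or of kind (II) with $P=q_0$. Let $\G$ be the finite set of diagrams obtained from it by flips and exchanges. Call a vertex \emph{still} if it is never flipped in $\G$.

\begin{proposition}\label{band}
The following two conditions cannot both hold.
\begin{enumerate}
\item Each still vertex is joined, through still vertices, to an axis point or to a corner of a face of the band.
\item Lemma \ref{replace}(2) applies, with one available $U$, to all classes $g$ formed by the monomials of $\G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that they hold. By (1), the cells outside the band carry heights whose increments agree along each edge with an end that is flipped in $\G$. We call these heights outer. Flips carry them along, and exchanges do not alter them. All neighbours of $P$ are mobile, and exactly one of $p_0,q_0$ carries a pin. So we can arrange that the outer increments are those of $h$ on $p_0p_1$, and those of $-h$ on $q_0q_1$. The $p_k$, $k\geq1$, which are ever flipped form an initial interval, because $i$ changes in steps of one, and they carry no pins when flipped. The same holds for the $q_k$. So the same relations hold for all edges along the band at these vertices.

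To a diagram in $\G$ attach a signed monomial as follows. Saddles outside the band get their signs from the outer heights, as in Corollary \ref{even}. Saddles in the band get the sign $-$. To both diagrams related by an exchange at $w_k$, attach the signed monomial obtained from the one of kind (I) by multiplying it by $(x_{w_k}^-)^2/x_Nx_S$. By \eqref{rel}, its image is the sum of the two monomials. In all cases, the exponent of $x^-_{w_k}$ is the number of the indices $i,j$ equal to $k$. Distinct diagrams have distinct monomials, because the saddles determine the parities of the numbers of flips, and hence $i$, $j$ and all outer increments.

A flip at $p_k$ which increases $i$ turns an outer maximum into a minimum. It removes $x^-$ at the $W$ face of $p_k$ and creates $x^-$ at its $S$ face, as far as these faces are in the band. A flip at $q_k$ which increases $j$ turns an outer minimum into a maximum. It removes $x^-$ at the $N$ face and creates $x^-$ at the $E$ face. So in the band, just as outside it, the face variables change according to \eqref{lower}. Then so do the vertex variables, by the characterisation of flips after \eqref{flip}.

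By Lemma \ref{lift}, the signed monomials add up to a representation $\tau$, and $\bar\tau=\sum g$. It is irreducible. Indeed, the image of a constituent of $\tau$ is a sum of classes, so the corresponding subset of $\G$ is closed under flips as well as under exchanges.

For small $s>0$, the representation $I_s=\nu^s\tau\rtimes\pi'$ is irreducible and Hermitian. The constituents $g\rtimes\pi'$ of $I_0$ are distinct, and unitarizable by (2). Take an analytic family of Hermitian forms on $I_s$. Its Jantzen filtration gives a sign $\epsilon(g)$ on each constituent, and $I_s$ is unitarizable for small $s>0$ if these signs agree \cite[section 3]{V}.

Let $M$ be the product of the $x_v$ flipped in $\G$. The representations $\nu^sM\times\nu^{-s}M$ carry positive forms, analytic near $s=0$. So in
$$
I'_s=\nu^sM\times\nu^{-s}M\rtimes I_s
$$
each constituent of $M^2g\rtimes\pi'$ has the sign $\epsilon(g)$. These constituents have multiplicity one. For small $s>0$, $I'_s$ is the orthogonal sum of the inequivalent representations $\nu^s(M^2m)\rtimes\pi'$, where $m$ runs over the signed monomials of $\tau$. Each summand is unitarizable by Lemma \ref{replace}(1).

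The sign of a constituent of $I_0'$ is the sign of the summand in whose limit it occurs. To see this, take a self-adjoint element of the Hecke algebra which acts as a projection of rank one on this constituent and as $0$ on the others. For small $s$ it has a simple eigenvalue close to $1$, and both signs are the sign of the form on its eigenvector. Apply this to the summand attached to an exchange. We see that two classes related by an exchange have the same sign. So all $\epsilon(g)$ agree, and $\pi$ is a limit of the unitarizable representations $I_s$. This is a contradiction.
\end{proof}

\section{Case of corank at most $21$}\label{s:21}

We keep the notation of section \ref{s:def}, assume that $\pi$ has corank $\leq21$, and derive a contradiction. This proves claim (2) of Conjecture \ref{conj} in these coranks. Together with \cite{AM} it gives Theorem \ref{main}(1). Note that $\deg f\leq21$.

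\subsection{There is only one pin in the holes}
By Proposition \ref{near}, each pin in a hole has at least four levels. Let $A_1\geq A_2\geq\cdots$ be the top levels of these pins in a vertical diagram. By \eqref{Nj} and Lemma \ref{count},
\begin{equation}\label{ineq}
N_{A_1+2}\geq1,\qquad N_{A_i+1}\geq2,\qquad N_l\geq N_{l+1}-1+\#\{i;\ A_i-3\leq l\leq A_i\}.
\end{equation}
Suppose that there are at least two pins, and let the top four levels of the first two have $t$ elements in common. Add up the bounds \eqref{ineq} given by these two pins, halving the last one, since it may be $N_0$. For $t=0,1,2,3,4$ we get $18$, $19\frac12$, $20$, $19\frac12$, $18$. A third pin raises the bound by at least $4$, which is too much.

If there are exactly two pins, they lie in different holes, because some hole is odd. These holes are single vertices. We claim that $N_{A_2+1}\geq3$. If $A_1=A_2$, the two vertices cut their row into three parts of positive weight. Otherwise the leg of the first pin passes through its mobile $SW$ neighbour, so in some diagram it has an edge of weight $\geq2$. The parts on both sides of the second pin have positive weight, and the claim follows. With it, the five bounds become $22\frac12$, $24$, $24\frac12$, $24$, $22\frac12$.

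So $f$ has exactly one hole, a vertex $P=(a,b)$ with one pin. Let $A+1$ be its row and $B$ its column. Thus $A\geq3$.

\subsection{The two sides of $P$}
Take the vertical or the horizontal diagrams of $f$, and apply Lemma \ref{count} with $r=A+1$. Let $W^+$, $W^0$, $W^-$ be the total weights to the right of, in, and to the left of the column $B$. Then $W^\pm\geq1$. Let $j_l^+$, $j_l^0$, $j_l^-$ be the numbers of pins of level $l$, other than $P$, in these three regions. By \eqref{Nj},
\begin{gather}
N_{A+1}=W^++W^0+W^-,\qquad N_A=N_{A+1}+j_A^++j_A^0+j_A^-,\label{sides}\\
\deg f\geq\tfrac72N_A+N_{A+1}+N_{A+2}+\cdots.\label{degree}
\end{gather}
The faces at $P$ are not free. So by \eqref{k}, the numbers $j_A^\pm$ and $j_{A+1}^\pm$ are the same for vertical and for horizontal diagrams. By the half-row we mean the part of the row $A+1$ to the right of $P$.

\subsection{A band on the inner side of $P$}\label{ss:inner}
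Suppose that $j_A^+=0$. Then the half-row carries no pins, and no leg ends at one of its vertices. All its vertices are mobile, by the transpose of Lemma \ref{diagram}(3). Suppose also that exactly one of its edges has weight $1$. Then the band with $p_0=P$ and $\ell=b-1$ is of kind (I).

All $p_k$, $k\geq1$, and $q_0$ are mobile in $f$. So exchanges affect neither the pins at frozen vertices other than $P$, nor the relative directions of the edges between frozen vertices. As in the proof of Proposition \ref{near}, these vertices are still. Both conditions of Proposition \ref{band} hold, with $U=\Gamma(f)\cup\{P\}$. This is impossible.

Thus $j_A^+=0$ implies that the edges of the half-row have total weight $\geq2$. In any case $W^++j_A^+\geq2$, and likewise $W^-+j_A^-\geq2$. By \eqref{sides} and \eqref{degree},
\begin{equation}\label{17}
N_A\geq4,\qquad\deg f\geq17 .
\end{equation}
By \eqref{degree}, we cannot have both $N_A\geq5$ and $N_{A+1}\geq3$. This gives the following facts, and their transposes.

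\begin{itemize}
\item[(a)] In every diagram, all edges of legs have weight $0$. So legs do not overlap and consist of frozen vertices. In particular $j_l^0=0$ for $l\geq A$.
\item[(b)] If $j_A^+\geq1$, then $W^+=1$. In this case the only edge of weight $1$ in the half-row precedes all its frozen vertices, and the vertices after a frozen one are frozen.
\end{itemize}

\subsection{A band on the outer side of $P$}\label{ss:outer}
We claim that $j_l^+\leq1$ for $l>A$. Otherwise take two successive legs of such pins, in the columns $B_1<B_2\leq l$. Follow the contour from the row $l+1$ down the first leg, and then up the second leg to the row $l+1$. By (a) and (b), all increments are $1$, and there are at least $l+2-B_1$ of them. Their sum is the change of height along $B_2-B_1$ edges of the row $l+1$, which is absurd. In the same way $j_l^-\leq1$.

So $N_{l+1}\geq N_l-1$ for $l>A$. If $N_{A+2}\geq3$, then \eqref{degree} gives $\deg f\geq14+2+3+2+1=22$. Hence $N_{A+2}\leq2$. By \eqref{Nj}, either $N_{A+1}=2$ and $j_{A+1}\geq1$, or $N_{A+1}=3$ and $j_{A+1}^+=j_{A+1}^-=1$. In both cases one side has weight $1$ and a pin of level $A+1$. By \ref{ss:inner} it has also a pin of level $A$. After a transposition, we may assume that
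$$
j_A^+\geq1,\qquad j_{A+1}^+=1 .
$$
These two conditions hold for both choices of diagrams. From now on we use the vertical ones.

All pins to the right of $P$ in the rows $>A+1$ are at vertices $(a',1)$. Otherwise the leg of such a pin contains, below its top, a vertex $z$ which is on the half-row or is of the form $(a',1)$. By (a) and (b), the $NE$ and $SE$ neighbours of $z$ are frozen, and the height is monotone along $NE,z,SE$. So the $E$ face of $z$ is free and horizontal, which is impossible.

In particular, there is one pin at $(a+b+1,1)$, and no leg ends at a vertex of the half-row. The contour from $P$ to this pin has exactly one negative increment. So the band with $q_0=P$ and $\ell=b$ is of kind (II). We shall verify both conditions of Proposition \ref{band}, and this will be the final contradiction.

\subsubsection{Condition (1)}
Here frozen means frozen in $f$. Call a frozen vertex \emph{released} if it is flipped in $\G$ and is not $P$ or one of the $p_k$. It has no pins, so Lemma \ref{diagram}(1) applies to it. It has a frozen east neighbour which is not a $p_k$: for $q_k$ this follows from (b), and other released vertices have no $p_k$ as a frozen east neighbour.

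Consider a sequence of flips and exchanges starting in $f$. We claim that when a released vertex $v$ is flipped for the first time, all its frozen west neighbours have already been flipped. Take the first failure. For $v$ to be an extremum, its east neighbour just mentioned must have been flipped before $v$. This is an earlier failure, and the claim follows.

Going west from a released vertex, we therefore arrive at some $p_k$, $k\geq1$. So released vertices are in the region $\Omega$ formed by the rows $\geq A+2$ and the columns $>B$. Let $y$ be a still vertex in $\Omega$ which is not on the band. If it carries a pin, it has an axis point as a neighbour. Otherwise it has a frozen east neighbour, which by the claim is still or an axis point. Going east, we reach the axis or the rows where nothing is flipped. So (1) holds for $y$.

Any still vertex other than $P$ is joined to an axis by frozen vertices. Suppose that one of these is flipped in $\G$, and consider the vertex preceding the first such. By the claim, it is on the band or in $\Omega$. This proves (1).

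\subsubsection{Condition (2)}
Let $k\geq A+2$ be the last row containing a mobile vertex of $f$. Then $f$ has no letters $>k$, so by Lemma \ref{count} nothing beyond the row $k$ is flipped in $\G$. It is enough to show that
$$
U=\{(a',b');\ a'+b'\leq2k+1\}
$$
is available. By \eqref{17}, $\pi'$ has at most $4$ letters. So by \eqref{six}, $f$ is the only small factor of $\pi$.

Suppose that $U$ meets $\Gamma(d)$, where $d$ is $c'$ or $c^*$. Since no component of $\Gamma(d)$ is small, $d$ is on the good line, and a row $\leq k$ of this line with a mobile vertex is followed by another such row. Let $r$ be the one of the numbers $k+\frac12$, $k+1$ which is on this line. Then $N_r(d)\geq1$.

Each of the rows $r'=r-3,\dots,r$ contains a vertex $(a',b')$ with $a',b'\geq2$ which is frozen in $d$. Indeed, the points of $\Gamma(f)$ and the corners of its faces are not mobile in $d$. Moreover, $\Gamma(f)$ is connected, reaches the row $k$, and contains the vertex $(a-1,b-1)$ with its faces.

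It follows that $d$ has pins of the levels $r'-1$ and $r'-2$. If the row $r'$ has a mobile vertex, apply Lemma \ref{diagram}(3), or its transpose, to the last frozen vertex on the way from $(a',b')$ to it. (By \eqref{Nj}, $j_l$ does not depend on the diagram.) If not, then the row $r'-1$ has none either, and Lemma \ref{diagram}(2) applies.

So $N_l(d)\geq N_{l+1}(d)\geq1$ for the five levels $l=r-5,\dots,r-1$. Since $N_{l+1}(d)\geq N_{l+1}(Y)$ and $N_l(Y)=\max(l-\alpha,0)$, we get $N_l(d)>N_l(Y)$ for each of them. Thus $\pi'$ has at least $5$ letters, which is false. Hence $U$ is available, and the proof of Theorem \ref{main}(1) is complete. \qed

\section{Case of corank $22$}\label{s:22}

\subsection{The representation}
Let $\LL=\Z$ and $P=(4,4)$. In the region $8\leq a+b\leq16$ prescribe
\begin{gather*}
h(4,4)=h(6,2)=0,\qquad h(5,3)=h(7,1)=1,\qquad h(8,0)=2,\\
h(a,b)=\tfrac{a-b}2\ \text{ if }a+b=16,\qquad h(a,b)=a-8\ \text{ if }a-b\geq10,
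\end{gather*}
and the opposite values at the transposed points. These values have the parity of $a$, and their differences do not exceed the distance $\max(|a-a'|,|b-b'|)$. So the minimum over the prescribed points $z$ of $h(z)$ plus the distance from $z$ extends them to a height on the region. This gives types to its faces. Let the faces with $a+b<8$ be saddles, and those with $a+b>16$ vertical. Let $\psi(v)\in\{0,1\}$ be the parity of $\val(v)$. The pins are
$$
P,\qquad (a,1)\text{ and }(1,a)\text{ for }a=7,11,13,15,\qquad(a,1)\text{ for odd }a\geq17 .
$$
Let $c$ be the class of this diagram. By \eqref{Nj},
$$
(j_0,\dots,j_7)=(1,1,1,3,0,2,2,2),\qquad(N_0,\dots,N_7)=(4,4,4,4,2,3,2,1),
$$
and $N_l=0$ for $l\geq8$. So $\deg c=22$.

Let $Z$ consist of the axis points, the pins, the rows $\geq8$, and the vertices $(12,2)$ and $(2,12)$. It is frozen: $(12,2)$ lies between a lower and a higher pin. All other vertices are mobile. Otherwise, by Lemma \ref{diagram}(1), two points of $Z$ would be joined through vertices outside $Z$ by a route along which the height is strictly monotone. On $Z$ the height continued from $P$ is $\pm h$, where $h=0$ at the axis points inside the row $4$. In the rows $\leq8$ we have $|h|\leq\frac{|a-b|}2$ on $Z$, with equality only in the row $8$ and on the diagonal. This excludes routes meeting the diagonal. On one side of the diagonal, the listed values show that a difference of heights equals the distance only along routes inside $Z$. Note that the mobile vertices form a connected set for the relation of being neighbours, and that each saddle has a mobile corner.

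Take $\rho$ and $\sigma$ with $\alpha\in\frac{15}2+\Z_{\geq0}$. They exist for both series, by the parametrisation of cuspidal representations \cite{M11}. (For the trivial $\rho$ and the Jordan blocks $2,4,\dots,14$, we get $\sigma$ on $\SO(57,F)$.) The line $\Z$ is bad. Put $\pi=\Phi(c)$. On the other line, $Y$ has no letters $\leq\alpha$, so $\Gamma(Y)$ has no point with $a+b\leq15$. By Lemma \ref{replace}, $\pi$ is unitarizable. It has corank $22$, and it is not of critical type.

We shall prove that $\pi$ is isolated. Then it is not in an A-packet, because it would otherwise be induced, by \ref{ss:A}.

\subsection{Absence of exchanges}

\begin{lemma}\label{rigid}
Let $m\in c$, let $w$ be a face, and let $\epsilon=\pm1$. Then $m'=m(x_Ex_W/x_Nx_S)^\epsilon$ is not in any class.
\end{lemma}

\begin{proof}
Otherwise compare our diagram of $m$ with the vertical diagram of $m'$. They have the same saddles and the same $j_l$. Their pin functions $\psi,\psi'$ satisfy \eqref{k}, where $k$ is $1$ on the faces which change from horizontal to vertical, $-1$ on those which change conversely, and $0$ on the others, with $2\epsilon$ added at $w$. In particular $k(w)\neq0$, and $|k|\leq1$ elsewhere. By \eqref{k}, $|k|\leq j_l$ on the strip $l$. The strips $l\geq8$ are vertical in both diagrams. So $w$ is not in them, nor in the strip $4$.

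Let $l\in\{5,6,7\}$. Since $j_4=0$, the pins of level $l$ are in columns of absolute value $\geq5$. So $k$ is constant on the ten faces of the strip $l$ between the columns $-5$ and $5$. One of these is a saddle, because the edges crossing the strip in these two columns have opposite increments. So the constant is $0$. Then $k\in\{0,-1\}$ on the remaining faces to the right, which are vertical for $m$, and $k\in\{0,1\}$ on those to the left, which are horizontal. These values are not possible at $w$.

So $w$ is in a strip $l\leq3$. There the height of $m$ is single-valued, and it has the same value at $P$ and at all axis points. For $t=1,2,3$, let $Q_t$ be the rectangle of the faces in the strips $t,\dots,3$ between the columns $0$ and $t$. It has opposite corners $P$ and $(2t,0)$. We cannot have $k=1$ on $Q_t$. For then all its faces are horizontal, except that $w$ may be vertical. The exception cannot occur for $t=2$, since $\val(4,2)$ is even. So the heights of $P$ and $(2t,0)$ would differ by $4$ or $2$.

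Since $j_2=1$, at least two of the three pins of $\psi'$ of level $3$ are in the columns $\pm3$. What follows is symmetric under transposition. Suppose that two are in the column $3$. By \eqref{k}, either $k=1$ on $Q_3$, or $k=2$ at a face of $Q_3$, which must be $w$. In the second case, $k=1$ on the left half of the strip $3$. This half is then horizontal, and the heights of $P$ and $(0,6)$ differ by $2$, which is false.

So the columns are $-3,t,3$, and we may assume $0\leq t\leq2$. If $t>0$, then $k=1$ on $Q_t$. If $t=0$, then $k=0$ on all strips $l\leq3$. Both are impossible.
\end{proof}

\subsection{Isolation}
Suppose that $\pi$ is a limit of other irreducible unitarizable representations. Their cuspidal supports converge to that of $\pi$, and we may assume that they differ from it \cite{T88}. Apply \ref{ss:J}, \ref{ss:U} and Proposition \ref{thin} to them, and pass to a subsequence. We get a representation $\tau\neq1$ in $R$ and a class $c_0$, such that $\bar\tau c_0$ is a sum of classes, one of which is $c$. If some $x_v$ has a positive exponent in all monomials of $c_0$, we move it to $\tau$. After this, $\bar\tau$ is thin. So $c$ occurs in $c_1c_0$ for a class $c_1$ of $\bar\tau$.

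\subsubsection{The class $c_0$ is $1$}
Let $m\in c$ be a term of $m_1m_0$, $m_i\in c_i$. By \eqref{rel} and Lemma \ref{rigid}, $m_1$ and $m_0$ have no common saddle, so $m=m_1m_0$. Each flip of $m$ comes from a flip of one factor, the other having the exponent $0$ at that vertex. No vertex is mobile in both $c_1$ and $c_0$, since their product is thin.

Two neighbouring mobile vertices of $c$ belong to the same factor. Indeed, by Lemma \ref{paths}(1) they are flippable in one monomial, where a common face is a saddle. Otherwise a flip of one of them would make it a saddle of both factors. By connectedness, all flips of $c$ take place in one factor, and so do all saddles. The monomial of the other factor is a fixed $m_*=\prod x_v^{n_v}$, involving only vertices in $Z$.

Suppose that some $n_v=-1$. A flip of $m_*$ at $v$ lowers the exponents of all neighbours, so none of them is mobile in $c$. Since $N_l(c)=0$ for $l\geq8$, this leaves $v=(13,1)$ or $(1,13)$. But then both factors have a mobile vertex in the row $7$, contrary to $N_7(c)=1$.

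Suppose that some $n_v>0$. If $v$ is $P$, $(7,1)$ or $(1,7)$, all faces at $v$ have mobile corners. So their types in a diagram of $m/m_*$ are the same as for $m$, and the number of pins at $v$ is $1-2n_v<0$. Any other $v\in Z$ is in a row $\geq6$, so $N_4(m_*)\geq2$. This is impossible too, since $N_4(c)=2$ and the class of $m/m_*$ has a mobile vertex in the row $4$.

Thus $m_*=1$. Since $\tau\neq1$, we get $c_0=1$, and $c$ occurs in $\bar\tau$.

\subsubsection{The class $c$ does not occur in $\bar\tau$}
Let $v_1,\dots,v_4$ be the neighbours of $P$ in cyclic order, and let $t_i=x_N^+x_S^+/x_E^+x_W^+$, taken at $v_i$. Consider the coefficient of $\prod x_{v_i}^{-1}$ in $\tau$, with all $x_{v_i}$ put equal to $0$. Multiplication by the $t_i$ then permutes the signed monomials. By the Laurent property used in Lemma \ref{polar}, this coefficient is divisible by each $1+t_i$, and so is its part in each orbit of the group generated by the $t_i$.

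By Lemma \ref{paths}(2), some term of this coefficient lies over a monomial of $c$. Write the part in its orbit as $Q\prod(1+t_i)$. The images of all terms of this part contain monomials of $c$, obtained by flips at the $v_i$. By Lemma \ref{rigid}, no face variable is squared in them. Count $x_w^-$ as $(x_w^+)^{-1}$. Then the degree in $x_w^+$ lies between $-1$ and $1$.

Let $w$ be the face at $P$ with corners $v_i$ and $v_{i+1}$. Then $t_i$ and $t_{i+1}$ have the same degree $\pm1$ in $x_w^+$. Hence all terms of $Q$ have degree $\mp1$ in $x_w^+$, for each of the four faces, and they survive in the product. So $c$ has a monomial in which all four faces at $P$ are saddles. There $\val(P)=0$, whereas $\psi(P)=1$. This contradiction shows that $\pi$ is isolated, and completes the proof of Theorem \ref{main}. \qed

\end{document}
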